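\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ddb}{\partial\bar{\partial}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Rigid Calabi-Yau 3-folds and spin 6-manifolds]
{Rigid Calabi-Yau $3$-folds with arbitrarily large $b_2$ and Calabi-Yau structures on spin $6$-manifolds}
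\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge1$ we obtain rigid simply connected non-K\"ahler Calabi-Yau 3-folds with $b_2=3n$ from hyperbolic 3-orbifolds. Flops and one conifold transition then give a Calabi-Yau structure on every closed simply connected spin 6-manifold with $b_3\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a {\it Calabi-Yau 3-fold} we mean a compact connected complex 3-fold $X$, not necessarily K\"ahler, with $\omega_X\simeq\cO_X$ and $H^i(X,\cO_X)=H^0(X,\Omega^i_X)=0$ for $i=1,2$. It is {\it rigid} if $H^1(X,T_X)=0$. A holomorphic volume form $\Psi$ is closed and $\int_X\Psi\wedge\bar\Psi\ne0$, so $b_3(X)$ is an even number which is at least $2$.

Hashimoto--Sano \cite[Theorem 1.1]{HS} proved that $b_2$ is unbounded among simply connected Calabi-Yau 3-folds. Their examples have $b_2=a+3$ and $b_3=256a^2-30a+232$ for $a\ge1$. We show that $b_2$ remains unbounded when $b_3$ takes its least possible value, and that for every other value of $b_3$ the spin condition is the only topological restriction.

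\begin{thm}\label{thm:rigid}
For every integer $n\ge1$ there is a rigid simply connected Calabi-Yau 3-fold $X$ which satisfies the $\ddb$-lemma and has
\[
b_2(X)=3n,\qquad b_3(X)=2,\qquad e(X)=6n,\qquad a(X)=0 .
\]
The underlying smooth manifold of $X$ carries infinitely many such complex structures, no two of which are bimeromorphic.
\end{thm}

\begin{thm}\label{thm:all}
Let $M$ be a closed oriented simply connected spin 6-manifold with $b_3(M)\ge4$. Then $M$ is orientation-preservingly diffeomorphic to a non-K\"ahler Calabi-Yau 3-fold which satisfies the $\ddb$-lemma.
\end{thm}

Torsion in the homology of $M$ is allowed. Taking connected sums of copies of $S^2\times S^4$ and $S^3\times S^3$, we see that every pair $(h^{1,1},h^{2,1})$ with $h^{1,1}\ge0$ and $h^{2,1}\ge1$ occurs, and Theorem \ref{thm:rigid} adds the pairs $(3n,0)$. The only simply connected 6-manifolds for which the existence of a Calabi-Yau structure is left undecided are spin with $b_3=2$. We do not settle this case in general. For instance, our construction does not reach $S^3\times S^3$.

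The examples of \cite{HS} satisfy the $\ddb$-lemma by Chen \cite{Ch}, and Sano \cite{Sa} found analogues in higher dimensions; see \cite{Le} for a recent account. They are smoothings of singular varieties and are not rigid. Calabi-Yau structures on $\#_k(S^3\times S^3)$ for $k\ge2$ were obtained by conifold transitions, following an idea of Clemens (\cite{Fr2}, \cite{LT}). The use of flops to vary the cubic form appears in \cite{Fr2} and \cite{OV}.

The construction closest to ours is that of Fine--Panov \cite[Section 3]{FP1}. They let the group of a hyperbolic orbifold, singular along a knot, act on $\SL_2(\bC)$ with a twist as in Ghys \cite{Gh}, and they resolve the quotient. Their 3-folds have a $\bC^*$-action, hence non-zero holomorphic 2-forms. We take this idea from them, but replace the knot by a trivalent graph and the abelian twist by a quaternionic one. This removes both the 2-forms and the deformations. Doubles of right-angled polytopes, which we also use, give symplectic examples with $b_3=0$ in \cite{FP2}.

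\subsection{Sketch of the construction}

We embed a trivalent graph $\Theta$ with $2n$ vertices in $S^3$ as the singular locus of a hyperbolic orbifold $\bH^3/\Gamma$. A 3-colouring of its edges defines an action of $\Gamma$ on $\SL_2(\bC)$. The quotient is singular along one rational curve for each of the $3n$ edges, and a crepant resolution $X$ is the 3-fold of Theorem \ref{thm:rigid}.

We compute $H_2(X,\bZ)$ from $\Theta$, and we obtain infinitely many disjoint $(-1,-1)$-curves on $X$ from closed geodesics (Propositions \ref{prop:H2} and \ref{prop:curves}). Given $M$, we choose $\Theta$ so that finitely many curves, subject to a single linear relation, give a presentation of $H_2(M,\bZ)$ (Lemma \ref{lem:graph}). Flops along other curves adjust the spin bordism class. We then contract the first set of curves and smooth the nodes.

\subsection{Notations}

Homology has integer coefficients unless others are indicated. We write $e(X)$ for the Euler number, $a(X)$ for the algebraic dimension, and $h^{p,q}=\dim H^q(X,\Omega_X^p)$. A {\it $(-1,-1)$-curve} is a smooth rational curve with normal bundle $\cO(-1)^{\oplus2}$. We put $G:=\SL_2(\bC)$, let $Q_8\subset \mathrm{SU}(2)$ be the quaternion group, and write $V:=Q_8/\{\pm1\}=\{1,\sigma_1,\sigma_2,\sigma_3\}$.

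\section{Preliminaries}

The next two results will produce our orbifolds. A circuit in the dual graph of a polyhedron is {\it prismatic} if no two of the edges which it crosses share a vertex.

\begin{thm}[Andreev; see {\cite[Theorem 2.1]{At}}]\label{thm:andreev}
Let $P$ be an abstract polyhedron with at least 6 faces, with vertices of valence 3 or 4, and without prismatic 4-circuits. Assume that $F\cap F''=\emptyset$ whenever $F,F',F''$ are faces such that $F\cap F'$ and $F'\cap F''$ are disjoint edges. Then $P$ is realized by a right-angled hyperbolic polyhedron of finite volume, whose ideal vertices are the 4-valent ones.
\end{thm}

\begin{thm}[Thurston; see \cite{DM}]\label{thm:dehn}
Let $O$ be an orientable hyperbolic 3-orbifold of finite volume whose cusps have cross-section $S^2(2,2,2,2)$. Fill each cusp with a rational tangle of cone angle $\pi$. If finitely many slopes are excluded at each cusp, the result is hyperbolic. Its volume is less than that of $O$, and tends to it as all slopes tend to infinity.
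\end{thm}

\begin{thm}[\cite{Ak}]\label{thm:akhiezer}
For a cocompact lattice $\Gamma_0\subset G$ we have $H^q(G/\Gamma_0,\cO)\simeq H^q(\Gamma_0,\bC)$.
\end{thm}

We shall verify the $\ddb$-lemma by the following criterion, where $F^\bullet$ is the Hodge filtration.

\begin{lem}\label{lem:hodge}
Let $X$ be a Calabi-Yau 3-fold with $b_3\ge2+2h^{1,2}$. Then equality holds and $b_2=h^{1,1}$. If moreover $F^2\cap\overline{F^2}=0$ in $H^3(X,\bC)$, then $X$ satisfies the $\ddb$-lemma. Both hypotheses hold if $X$ is rigid.
\end{lem}

\begin{proof}
By Serre duality, $h^{2,1}=h^{1,2}$, and $h^{p,q}=0$ unless $p=q$ or $p+q=3$. So a non-zero differential in the Fr\"olicher spectral sequence would start or end in total degree 3. The hypothesis on $b_3$ excludes this.

By \cite[(5.21)]{DGMS}, it remains to see that each $H^k(X,\bC)$ is a pure Hodge structure of weight $k$. This is clear for $k\ne3$. In degree 3 we have $F^3=\bC\Psi$ and $F^1=(F^3)^\perp$, so $H^3=F^1\oplus\overline{F^3}$. Since $\dim F^2=b_3/2$, the only remaining condition is $F^2\cap\overline{F^2}=0$. If $X$ is rigid, then $h^{2,1}=0$ because $T_X\simeq\Omega_X^2$, and thus $F^2=\bC\Psi$.
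\end{proof}

The flop of a Calabi-Yau 3-fold along a $(-1,-1)$-curve has trivial canonical bundle. It also has the same Hodge numbers, by the blow-up formula of \cite{RYY} applied to the common blow-up. In particular, flops preserve the class of rigid Calabi-Yau 3-folds.

\begin{thm}[{\cite[Section 4]{Fr1}, \cite[Theorem 1.6]{Fr4}}]\label{thm:friedman}
Let $X$ be a Calabi-Yau 3-fold satisfying the $\ddb$-lemma, and let $X\to\bar X$ contract disjoint $(-1,-1)$-curves $C_1,\dots,C_k$ to nodes. Then $\bar X$ has unobstructed deformations, $\Hom(\Omega^1_{\bar X},\cO_{\bar X})=H^0(X,T_X)$, and there is an exact sequence
\[
0\to H^1(X,T_X)\to\Ext^1(\Omega^1_{\bar X},\cO_{\bar X})\to\bC^k\to H_2(X,\bC).
\]
Here $\bC^k$ is the space of first order deformations of the nodes, and its $i$-th basis vector is sent to $[C_i]$.
\end{thm}

For a finitely generated abelian group $H$, put $\fB(H):=\Omega_6^{\mathrm{Spin}}(K(H,2))$. This group is finitely generated. A closed oriented simply connected spin 6-manifold $M$ and a homomorphism $\varphi\colon H_2(M)\to H$ define a class $[M,\varphi]\in\fB(H)$.

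\begin{thm}\label{thm:class}
Let $M,M'$ be closed oriented simply connected spin 6-manifolds with $b_3(M)=b_3(M')$.
\begin{enumerate}
\item[(i)] {\rm(\cite[Theorem 5]{Wa})} If $H_2(M)$ is torsion free, then
\[
x^2y\equiv xy^2 \pmod 2,\qquad 4x^3\equiv p_1x\pmod{24}
\]
for $x,y\in H^2(M,\bZ)$. Among such manifolds, $M$ is determined by $b_3$, the group $H^2$, its cubic form and the linear form $p_1$.
\item[(ii)] {\rm(\cite{Zh}, \cite[Theorem D]{Kr})} If $[M,\varphi]=[M',\varphi']$ in $\fB(H)$ for isomorphisms $\varphi,\varphi'$, then $M$ and $M'$ are orientation-preservingly diffeomorphic.
\end{enumerate}
\end{thm}

\section{Construction of rigid Calabi-Yau 3-folds with arbitrarily large $b_2$}

\subsection{Construction of the examples}

\begin{defn}
An {\it admissible graph} is a finite trivalent graph, possibly with multiple edges, whose edges are coloured by $\sigma_1,\sigma_2,\sigma_3$ so that the three colours occur at each vertex and the edges of any two colours form a single cycle.
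\end{defn}

The graph with two vertices and three edges joining them is admissible. Admissibility is preserved if a vertex is replaced by a triangle, each side of which gets the colour of the opposite outgoing edge. Hence there is an admissible graph with $2n$ vertices and $3n$ edges for every $n\ge1$.

\begin{lem}\label{lem:orbifold}
An admissible graph $\Theta$ can be embedded in $S^3$ so that the orbifold with cone angle $\pi$ along $\Theta$ is hyperbolic. Infinitely many volumes arise in this way.
\end{lem}

\begin{proof}
Let $\cT$ be a simplicial triangulation of $S^2$ in which some pairwise disjoint edges are marked. In each triangle, join the midpoints of the sides to one another. Then split the midpoint of each marked edge into two trivalent vertices, one in each adjacent triangle, joined by a short edge. We obtain a polyhedron $P$ with a triangular face for each triangle of $\cT$ and one further face for each vertex of $\cT$.

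Two faces of $P$ share an edge exactly when they correspond to a triangle and one of its vertices, or to the ends of a marked edge. They share only a vertex exactly when they correspond to the ends, or to the two adjacent triangles, of an unmarked edge. As the marked edges are disjoint, every 4-circuit passes through a triangular face and so is not prismatic. The last condition of Theorem \ref{thm:andreev} is vacuous if $F'$ is triangular. If $F'$ comes from a vertex of $\cT$, the list above shows that two of its neighbours meet only when they are consecutive around $F'$. Thus $P$ is a right-angled hyperbolic polyhedron.

Now draw $\Theta$ on $S^2$ with transverse crossings, the edges of colour $\sigma_3$ being short and free of crossings. Cover each short edge and each crossing by a quadrilateral which the four outgoing arcs leave through four different sides. Divide it by a diagonal, which in the first case crosses the short edge and is marked. Cover the remaining arcs by strips of triangles, and extend all this to a triangulation $\cT$ as above. Up to isotopy, the drawing then lies in the 1-skeleton of $P$ and contains all its trivalent vertices.

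The double of $P$ is a hyperbolic orbifold. Its underlying space is $S^3$ minus the 4-valent vertices, and its singular locus is the 1-skeleton of $P$. Filling a cusp with a rational tangle pairs up the four edges at that vertex, and each of the three pairings comes from infinitely many slopes. Choose pairings which follow the drawing and are arbitrary on the unused edges. The singular locus becomes the disjoint union of $\Theta$ and some circles. If there is a circle, then by connectedness it passes a 4-valent vertex together with a different component. Changing the pairing there absorbs the circle into that component. After removing all circles in this way, we apply Theorem \ref{thm:dehn}.
\end{proof}

Fix such an embedding of an admissible graph $\Theta$ with $2n$ vertices and edge set $E$. Let $\Pi:=\pi_1(S^3\setminus\Theta)$ and let $m_e$ be a meridian of $e\in E$. The orbifold group is the cocompact lattice
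\[
\Gamma=\Pi/\langle\langle m_e^2\rangle\rangle\subset\PSL_2(\bC).
\]
Up to conjugacy, its non-trivial finite subgroups are the groups $\langle m_e\rangle$ and the vertex groups $V_v\simeq V$. The axis of an involution is folded back at each vertex, so it covers a single edge. Hence conjugacy classes of involutions correspond to edges.

By Alexander duality, $H_2(S^3\setminus\Theta)=0$, and $H_1(\Pi)$ is a free abelian group generated by the $m_e$ with one relation at each vertex. It follows that every central extension of $\Pi$ splits. It also follows that the colouring defines a homomorphism $c\colon\Gamma\to V$, which is injective on finite subgroups.

Lift $\Pi\to\PSL_2(\bC)$ and $\Pi\to V$ to homomorphisms $\gamma\mapsto\tilde\gamma\in G$ and $\gamma\mapsto\rho(\gamma)\in Q_8$. Both lifts send $m_e^2$ to $-1$. Therefore
\[
\gamma\cdot g:=\rho(\gamma)\,g\,\tilde\gamma^{-1}
\]
is an action of $\Gamma$ on $G$. It preserves the bi-invariant holomorphic volume form, and it acts on the space $\mathfrak{sl}_2$ of right-invariant vector fields by $\operatorname{Ad}\rho$. Thus each $\sigma_i$ acts on $\mathfrak{sl}_2$ with eigenvalues $1,-1,-1$, and $\mathfrak{sl}_2^V=0$.

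Let $o\in\bH^3$ be the fixed point of $\mathrm{SU}(2)$. The map $g\mapsto g^{-1}o$ is proper and equivariant, so our action is proper and cocompact. The torsion free group $\Gamma_0:=\ker c$ acts by right translations. We obtain a compact manifold and a compact normal space
\[
W:=G/\Gamma_0,\qquad Y:=\Gamma\backslash G=W/V.
\]

We describe the singularities of $Y$. A vertex group fixes exactly two points $\pm g$, because $Q_8$ has a unique faithful 2-dimensional representation and it is irreducible. So each vertex gives two points of $Y$, which we call {\it special}. Near them $Y$ is $\bC^3/V$, with $V$ acting by even sign changes.

An involution $\delta$ fixes the set $\{g\mid g\tilde\delta g^{-1}=\rho(\delta)\}$, which is a coset of a maximal torus. Its image in $W$ is a component of the fixed locus of $c(\delta)$ and is covered by $\bC^*$, so it is an elliptic curve. Another involution in a vertex group containing $\delta$ acts on this curve with an isolated fixed point. Hence the singular locus of $Y$ consists of rational curves $Z_e$ $(e\in E)$, and $Z_e$ passes through the four special points belonging to the ends of $e$.

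Let $\mu\colon X\to Y$ be the following crepant resolution. Away from the special points it is the minimal resolution of the transverse $A_1$-singularities. At a special point it is the toric resolution of $\bC^3/V$ given by joining the midpoints of the sides of the defining triangle. The exceptional locus $D=\sum D_e$ is an SNC divisor. Each $D_e$ is a smooth rational surface, ruled over $Z_e$ with four reducible fibres.

If $e,f,g$ are the edges at a vertex, then $\mu^{-1}(y)$ consists of three $(-1,-1)$-curves for each of its two special points $y$. The one in $D_f\cap D_g$, say $C$, satisfies
\begin{equation}\label{eq:vertex}
D_e\cdot C=1,\qquad D_f\cdot C=D_g\cdot C=-1 .
\end{equation}

\begin{thm}\label{thm:example}
$X$ is a rigid simply connected Calabi-Yau 3-fold with $b_2=3n$ and $b_3=2$, and it satisfies the $\ddb$-lemma.
\end{thm}

\begin{proof}
The invariant volume form trivializes $\omega_X$.

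\begin{claim}
$H^q(W,\cO_W)^V$ has dimension $1,0,0,1$ for $q=0,1,2,3$, and $H^q(W,\Omega^1_W)^V=0$ for all $q$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\chi$ be a non-trivial character of $V$. The space $\bH^3/\ker(\chi\circ c)$ is the double cover of $S^3$ branched along the edges of two of the colours. These edges form a knot, so the cover is a rational homology sphere. Each eigenspace of $V$ in $H^1(\Gamma_0,\bC)$ is invariant under some $\ker\chi$, hence $H^1(\Gamma_0,\bC)=0$.

By Theorem \ref{thm:akhiezer} and Serre duality, $H^q(\cO_W)=0$ for $q=1,2$. The group $V$ acts trivially on the lines $H^0(\cO_W)$ and $H^3(\cO_W)$, since it preserves the volume form. Finally $\Omega^1_W=\cO_W\otimes\mathfrak{sl}_2^*$ and $(\mathfrak{sl}_2^*)^V=0$.
\end{proof}

\begin{claim}
$R\mu_*\Omega_X^1(\log D)$ is the sheaf $\Omega_Y^{[1]}$ of $V$-invariant 1-forms.
\end{claim}

\begin{proof}[Proof of Claim]
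We may work over $\bC^3/V$. Let $\bar B_i$ be the image of $\{z_i=0\}$ and $B_i$ its strict transform. The forms $dz_i/z_i$ trivialize $\Omega_X^1(\log(D+\sum B_i))$, so there is a residue sequence
\[
0\to\Omega^1_X(\log D)\to\cO_X^{\oplus3}\to\textstyle\bigoplus_i\cO_{B_i}\to0 .
\]
Toric singularities are rational. Hence $R\mu_*$ of the last map is $\cO_Y^{\oplus3}\to\bigoplus\cO_{\bar B_i}$. This is the invariant part of the residue map on $\bC^3$, so it is surjective with kernel $\Omega_Y^{[1]}$.
\end{proof}

Since $R\mu_*\cO_X=\cO_Y$, the first claim gives $h^{0,1}=h^{0,2}=0$. The two claims together show that $\Omega^1_X(\log D)$ has no cohomology. The residue sequence along $D$ now yields
\[
H^q(X,\Omega^1_X)\simeq\textstyle\bigoplus_{e}H^{q-1}(D_e,\cO_{D_e}).
\]
Thus $h^{1,1}=3n$ and $h^{1,0}=h^{1,2}=h^{1,3}=0$, and Serre duality gives $h^{2,0}=h^{2,1}=0$. So $X$ is a rigid Calabi-Yau 3-fold, and Lemma \ref{lem:hodge} applies.

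The open set $X^0:=X\setminus D$ is the quotient by $\Gamma$ of the complement in $G\sim S^3$ of a locally finite union of curves. This complement is 2-connected, so
\begin{equation}\label{eq:X0}
\pi_1(X^0)=\Gamma,\qquad H_2(X^0)=H_2(\Gamma).
\end{equation}
A small loop around $D_e$ represents $m_e$, and the $m_e$ normally generate $\Gamma$. Hence $\pi_1(X)=1$.
\end{proof}

\subsection{Some properties of $X$}

Let $(x_e)$ be the standard basis of $\bZ^E$. Let $L\subset\bZ^E$ be generated by the vectors $2x_e$ and the vectors $x_e+x_f+x_g$, where $e,f,g$ are the edges at a vertex.

\begin{prop}\label{prop:H2}
The map $\alpha\mapsto\sum_e(D_e\cdot\alpha)x_e$ is an isomorphism $H_2(X)\simeq L$.
\end{prop}

\begin{proof}
We have $H_2(X,X^0)\simeq H^4(D,\bZ)=\bZ^E$. By \eqref{eq:X0}, the sequence of the pair reads
\[
H_2(\Gamma)\to H_2(X)\to\bZ^E\to H_1(\Gamma),
\]
where $x_e\mapsto m_e$. The kernel of the last map is $L$, so we must show that the first map vanishes.

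\begin{claim}
$H_2(\Gamma)$ is generated by the images of the groups $H_2(V_v)$.
\end{claim}

\begin{proof}[Proof of Claim]
Dually, we show that a central extension $\hat\Gamma$ of $\Gamma$ by $\bC^*$ splits if it splits over every $V_v$. Choose a lift $s\colon\Pi\to\hat\Gamma$, and put $\kappa_e:=s(m_e)^2\in\bC^*$ for each oriented edge $e$. At a vertex $v$ we have a relation $m_em_fm_g=1$. The preimage of $V_v$ is abelian, so $\kappa_e\kappa_f\kappa_g=1$. Thus $\kappa$ is a character of the free abelian group $H_1(\Pi)$, and it has a square root $\psi$. The homomorphism $s\psi^{-1}$ kills all $m_e^2$ and splits $\hat\Gamma$.
\end{proof}

Let $U$ be a small conical neighbourhood of a special point belonging to $v$. As in \eqref{eq:X0}, the smooth locus of $U$ has second homology $H_2(V_v)$, a finite group. Its map to $H_2(X)$ factors through $H_2(\mu^{-1}(U))\simeq\bZ^3$, so it is zero.
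\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The Betti numbers, and hence the Euler number, are given by Theorem \ref{thm:example}. The divisors $D_e$ span $\Pic X=H^2(X,\bZ)$ rationally. If $D'$ were another prime divisor, some $kD'-\sum a_eD_e$ with $k>0$ would be the divisor of a meromorphic function. This function would be holomorphic on the smooth locus of $Y$, hence on $Y$, hence constant, which is absurd. So the $D_e$ are the only prime divisors, and $a(X)=0$. In particular $X$ is not K\"ahler, as $h^{2,0}=0$ would then force it to be projective.

A bimeromorphic map between 3-folds with trivial canonical bundles is an isomorphism in codimension one. Thus the fundamental group $\Gamma$ of the complement of all divisors is a bimeromorphic invariant of $X$. By Lemma \ref{lem:orbifold} and Mostow rigidity, a fixed $\Theta$ gives infinitely many groups $\Gamma$.

Finally, $D_e^3=K_{D_e}^2=4$ and $c_2(X)\cdot D_e=e(D_e)-K_{D_e}^2=4$, and the other triple products of the $D_e$ are determined by \eqref{eq:vertex}. By Proposition \ref{prop:H2} and Theorem \ref{thm:class}(i), the diffeomorphism type of $X$ depends only on the abstract graph $\Theta$.
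\end{proof}

We call $x_e-x_f-x_g\in L$ a {\it vertex class} when $e,f,g$ are the edges at a vertex. By \eqref{eq:vertex}, any two vertex classes at one vertex are represented by disjoint $(-1,-1)$-curves, one over each special point. We call $2x_e+2x_f$ a {\it long class} when $e$ has colour $\sigma_1$ and $f$ has colour $\sigma_3$.

\begin{prop}\label{prop:curves}
$X$ contains a family of pairwise disjoint $(-1,-1)$-curves which avoid the fibres over the special points and represent every long class infinitely many times.
\end{prop}

\begin{proof}
Let $T\subset G$ be the maximal torus containing the lifts of $\sigma_2$, and let $\ell_0\subset\bH^3$ be its axis, with an orientation. Since $Q_8$ normalizes $T$, the group $\Gamma$ permutes the cosets $Tg$. So the images in $Y$ of two cosets are equal or disjoint. Cosets correspond bijectively to oriented geodesics by $Tg\mapsto\ell=g^{-1}\ell_0$. The coset $\gamma\cdot Tg$ corresponds to $\gamma\ell$, with the orientation reversed exactly when $c(\gamma)\in\{\sigma_1,\sigma_3\}$.

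Fix edges $e,f$ of colours $\sigma_1,\sigma_3$. Consider common perpendiculars $\ell$ to the disjoint axes of a conjugate $\delta$ of $m_e$ and a conjugate $\delta'$ of $m_f$.

\begin{claim}
These geodesics $\ell$ form infinitely many $\Gamma$-orbits.
\end{claim}

\begin{proof}[Proof of Claim]
The stabilizer of $\ell$ contains $\delta\delta'$ and acts cocompactly on $\ell$. So each orbit is a locally finite family of geodesics. Fix $\delta$ with axis $(0,\infty)$. If the axis of $\delta'$ has endpoints $p,q$, then $\ell$ has endpoints $\pm\sqrt{pq}$. As $\Gamma$ is a lattice, we can make both $p$ and $q$ arbitrarily close to any given point of $\bC^*$. Hence the union of the orbits is not locally finite.
\end{proof}

Discard the finitely many orbits of axes of involutions. The stabilizer $\Lambda\subset\Gamma$ of a remaining $\ell$ acts faithfully on $\ell$, so it is infinite dihedral. The involutions $\delta,\delta'$ have different colours, so they represent its two conjugacy classes of involutions. We may therefore assume $\Lambda=\langle\delta,\delta'\rangle$. Then $\Lambda$ is also the stabilizer of a coset $Tg$ corresponding to $\ell$.

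On $Tg\simeq\bC^*$, the element $\delta\delta'$ acts as $w\mapsto\lambda w$ with $|\lambda|\ne1$, while $\delta$ and $\delta'$ act as inversions with two fixed points each. Thus $Tg/\Lambda\simeq\bP^1$ injects into $Y$. The stabilizer of a point of $Tg$ lies in $\Lambda$, so the image avoids the special points. It meets the singular locus in two points of $Z_e$ and two points of $Z_f$.

At each of the four fixed points, choose coordinates in which the involution is $(x,y,z)\mapsto(-x,-y,z)$ and $Tg=\{y=z=0\}$. In the chart $(x^2,y/x,z)$ of $X$, the strict transform $C$ of our curve is $\{y/x=z=0\}$. So $C$ is smooth and transverse to $D$, and $[C]=2x_e+2x_f$.

In this chart the normal bundle $N_C$ is generated by $x\partial_y$ and $\partial_z$. A section of $N_C$ therefore pulls back to a $\Lambda$-invariant holomorphic section of the normal bundle of $Tg$. Right-invariant vector fields identify that bundle with $Tg\times\mathfrak{sl}_2/\operatorname{Lie}T$, and $c(\delta\delta')=\sigma_2$ acts on the second factor by $-1$. We get a holomorphic map $u\colon\bC^*\to\bC^2$ with $u(\lambda w)=-u(w)$. It is bounded, hence constant, hence zero. Thus $H^0(N_C)=0$. Since $\deg N_C=-2$, the curve $C$ is a $(-1,-1)$-curve. Different orbits of geodesics give disjoint curves.
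\end{proof}

\section{Calabi-Yau structures on spin 6-manifolds}

\subsection{Conifold transitions of rigid 3-folds}

The period argument below follows the idea of Friedman \cite{Fr3} and Li \cite{Li}. We include it because our 3-folds are not K\"ahler.

\begin{prop}\label{prop:smoothing}
Let $C_1,\dots,C_k$ $(k\ge1)$ be disjoint $(-1,-1)$-curves on a rigid simply connected Calabi-Yau 3-fold $X$. Assume that the space of linear relations among their classes in $H_2(X,\bC)$ has dimension $d$ and contains a relation with no zero coefficient. Then the contraction $\bar X$ has arbitrarily small smoothings $X_s$ which are simply connected Calabi-Yau 3-folds satisfying the $\ddb$-lemma, with
\[
H_2(X_s)=H_2(X)/\langle[C_1],\dots,[C_k]\rangle,\qquad b_3(X_s)=2+2d .
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:friedman}, the Kuranishi space of $\bar X$ is a $d$-dimensional polydisc $\Delta$. Near the $i$-th node the family is $\sum z_j^2=t_i(s)$. The differentials $dt_i(0)$ are all non-zero and span the cotangent space. Choose $v\in\bC^d$ with $dt_i(0)(v)\ne0$ for all $i$, and let $s=\lambda v$ with $\lambda>0$ small.

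The smooth fibre $X_s$ is obtained from $X$ by surgery on the spheres $C_i$. This gives the assertions on $\pi_1$ and $H_2$. It also gives $e(X_s)=e(X)-2k$, from which $b_3(X_s)$ follows.

Nodes are rational singularities, so $H^i(\cO_{\bar X})=0$ for $i=1,2$. The same then holds on $X_s$, and the volume form of $\bar X$ extends to a holomorphic family of volume forms $\Psi_s$. The sheaf $\Omega^1_{\bar X}$ is torsion free, so its sections inject into $H^0(\Omega_X^1)=0$. By Serre duality and Theorem \ref{thm:friedman}, we have $h^2(\Omega^1_{\bar X})=d$ and $h^3(\Omega^1_{\bar X})=0$. The sheaf of relative differentials is flat over $\Delta$, so semicontinuity gives
\[
h^{1,0}(X_s)=0,\qquad h^{2,0}(X_s)=h^{1,3}(X_s)=0,\qquad h^{1,2}(X_s)\le d .
\]
By Lemma \ref{lem:hodge}, we have $\dim F^2H^3(X_s,\bC)=d+1$, and it remains to show that $F^2\cap\overline{F^2}=0$.

Let $\nu_i\in H^3(X_s,\bZ)$ be dual to the vanishing spheres, so that $\langle\nu_i,\nu_j\rangle=0$ for the cup product pairing. Put $A_i(s):=\langle\nu_i,\Psi_s\rangle$. Integration in the local model shows that $A_i$ is $t_i$ times a unit, and that all periods are bounded as long as the arguments of the $t_i$ are. By the Picard--Lefschetz formula and the Riemann extension theorem,
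\[
[\Psi_s]=\theta(s)+\frac{\eta}{2\pi\sqrt{-1}}\sum_iA_i\log A_i\cdot\nu_i
\]
in a flat frame, where $\theta$ is holomorphic on $\Delta$ and $\eta=\pm1$.

The classes $\Psi_0':=[\Psi_s]$ and $\Psi'_j:=\partial[\Psi_s]/\partial s_j$ $(1\le j\le d)$ lie in $F^2$. Along our ray,
\[
\Psi'_j=\frac{\eta\log\lambda}{2\pi\sqrt{-1}}\sum_i\partial_jA_i\cdot\nu_i+O(1),\qquad\langle\nu_i,\Psi'_j\rangle=\partial_jA_i .
\]
For the Hermitian form $h(\alpha,\beta):=\sqrt{-1}\langle\alpha,\bar\beta\rangle$ and $j,l\ge1$, we obtain
\[
h(\Psi'_j,\Psi'_l)=\frac{\eta\log\lambda}{\pi}\sum_i\partial_jA_i\,\overline{\partial_lA_i}+O(1),\qquad h(\Psi'_j,\Psi'_0)=O(1).
\]
The matrix $(\sum_i\partial_jA_i\overline{\partial_lA_i})$ is positive definite at $s=0$. Also $|h(\Psi_0',\Psi_0')|$ is the total volume of $X_s$, which is bounded away from $0$. So the Gram matrix of $\Psi'_0,\dots,\Psi'_d$ is invertible for small $\lambda$, that is, $h$ is non-degenerate on $F^2$. Since $\langle F^2,F^2\rangle=0$, the space $F^2\cap\overline{F^2}$ lies in the kernel of $h|_{F^2}$ and therefore vanishes.
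\end{proof}

\subsection{Flops and spin bordism}

For $h\in H$, let $P(h)\in\fB(H)$ be the class of $\bP^3$ with the homomorphism sending a line to $h$. Complex conjugation shows that $P(-h)=-P(h)$.

\begin{lem}\label{lem:flop}
Let $X^+$ be the flop of a simply connected Calabi-Yau 3-fold $X$ along a $(-1,-1)$-curve $C$, and let $\varphi$ be a homomorphism from $H_2(X)=H_2(X\setminus C)=H_2(X^+)$ to $H$. Then
\[
[X^+,\varphi]=[X,\varphi]\pm P(\varphi[C]),
\]
with a universal sign.
\end{lem}

\begin{proof}
Let $S^1$ act on $\bC^2\times\bC^2$ with weights $(1,1,-1,-1)$. The flop replaces $U=(S^3\times D^4)/S^1$ by $U^+=(D^4\times S^3)/S^1$. The spin structures and the maps to $K(H,2)$ agree outside these sets. So the two bordism classes differ by the class of $U\cup-U^+=S^7/S^1$. Conjugating the last two coordinates identifies this manifold with $\bP^3$, and $C$ with a line.
\end{proof}

\begin{lem}\label{lem:generate}
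The classes $P(h)$ for $h\in H$ generate $\fB(H)$.
\end{lem}

\begin{proof}
Represent a given class by $(N,\varphi)$ with $N$ simply connected. A torsion element of $H_3(N)$ is represented by an embedded 3-sphere, by the theorems of Hurewicz and Whitney. Its normal bundle is trivial since $\pi_2(\mathrm{SO}(3))=0$. Surgery on it preserves the bordism class. It replaces $H_3(N)$ by the quotient by this element, because a torsion class has zero intersection with all 3-cycles. Thus we may assume that $H_3(N)$ is torsion free, and then so is $H_2(N)$ by duality. By naturality we may assume further that $H=H_2(N)$ and $\varphi=\mathrm{id}$.

The polynomial $\chi_N(x):=(4x^3-p_1x)/24$ on $\Hom(H,\bZ)$ is an additive invariant of classes in $\fB(H)$. Regard $a\in H$ as a linear form in $x$. Then the polynomial of $P(a)$ is $B(a):=(a^3-a)/6$. The group generated by the $B(a)$ contains
\begin{gather*}
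Q(a,b):=B(a+b)-B(a)-B(b)=ab(a+b)/2,\\
a=Q(a,a)-6B(a),\qquad ab^2=Q(a,b)+Q(a,-b),\\
abc=Q(a+c,b)-Q(a,b)-Q(c,b).
\end{gather*}
By the first congruence in Theorem \ref{thm:class}(i), an integral combination of these has the same cubic part as $\chi_N$. The difference is linear, and it is integer-valued by the second congruence. So $\chi_N$ lies in this group.

Hence a connected sum of $N$ with suitable copies of $\bP^3$ has $\chi=0$. The kernel of the map from its second homology to $H$ is a direct summand, and we do surgery on 2-spheres representing a basis of it. The result has $H_2=H$, zero cubic form and $p_1=0$. By Theorem \ref{thm:class}(i), it is a connected sum of copies of $S^2\times S^4$ and $S^3\times S^3$. It therefore bounds a boundary connected sum of copies of $S^2\times D^5$ and $S^3\times D^4$, over which the map to $K(H,2)$ extends.
\end{proof}

\subsection{Choice of the graph}

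For odd $n$, let $\Theta_n$ be the M\"obius ladder. It has vertices $v_j$ $(j\in\bZ/2n)$, edges $e_j$ joining $v_j$ to $v_{j+1}$, and edges $f_j=f_{j+n}$ joining $v_j$ to $v_{j+n}$. Give $e_j$ the colour $\sigma_1$ for even $j$ and $\sigma_2$ for odd $j$, and give $f_j$ the colour $\sigma_3$. Passing along $e_j$ and then $f_{j+1}$ raises the index by $n+1$, and $\gcd(n+1,2n)=2$. So $\Theta_n$ is admissible. We put $u_j:=2x_{e_j}$ and $t_j:=2x_{f_j}$. Then $t_j+u_k$ is a long class whenever $k$ is even.

\begin{lem}\label{lem:graph}
Let $H$ be a finitely generated abelian group and $\Sigma\subset H$ a finite subset. For some odd $n$, the lattice $L$ of $\Theta_n$ has a surjection $\varphi\colon L\to H$ and a finite family $\cK$ of elements with the following properties.
\begin{enumerate}
\item[(i)] $\cK$ consists of at most two vertex classes at each vertex and at least one long class. It generates $\ker\varphi$.
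\item[(ii)] Up to a scalar, there is exactly one linear relation among the members of $\cK$, and none of its coefficients is zero.
\item[(iii)] Every element of $\Sigma$ is the image of a long class.
\end{enumerate}
\end{lem}

\begin{proof}
Write $H=\bZ^r/R$ and choose a basis $\xi_1,\dots,\xi_q$ of $R$. We construct a walk $0=h_0,h_1,\dots,h_n$ in $\bZ^r$. Step $j$ carries a sign $\varepsilon_j$ and is either {\it free} or {\it bound}. A bound step comes with an even index $k(j)$, where $0\le k(j)<j$, and satisfies
\[
h_j=h_{j-1}-\varepsilon_jh_{k(j)} .
\]
A {\it pause} is a bound step with $k(j)=0$ and $\varepsilon_j=1$. Let $J$ denote the set of bound steps. The walk has three stages.

\begin{enumerate}
\item[(a)] Steps $1,3,\dots,2r+1$ are pauses. For $1\le i\le r$, step $2i$ is free, $\varepsilon_{2i}=1$, and $h_{2i}$ is the $i$-th basis vector of $\bZ^r$. All later steps are bound.
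\item[(b)] Using pauses and steps with $k(j)\in\{2,4,\dots,2r\}$, we visit a lift of each element of $\Sigma$ at an even time, and each $\xi_i$ at an even time $k_i$. Each such visit is followed by a pause. We put $k_0:=0$.
\item[(c)] We append steps until, in the free abelian group on the symbols $[k]$,
\[
\sum_{j\in J}\varepsilon_j[k(j)]=\sum_{i=0}^qc_i[k_i]
\]
with all $c_i=1$. This is possible because a new step can add any earlier even symbol with either sign. If the length is now even, we append one more pause, so that $n$ is odd and $c_0=2$.
\end{enumerate}

For $1\le j\le n$, put $\varepsilon_{j+n}:=\varepsilon_j$ if $j\in J$ and $\varepsilon_{j+n}:=-\varepsilon_j$ otherwise. Let $\cK$ consist of
\begin{align*}
\alpha_j&:=\varepsilon_j(x_{e_j}-x_{e_{j-1}})-x_{f_j} &&(1\le j\le2n),\\
\beta_i&:=x_{f_{k_i+1}}-x_{e_{k_i}}-x_{e_{k_i+1}} &&(0\le i\le q),\\
w_j&:=t_j+u_{k(j)} &&(j\in J).
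\end{align*}
Here $\alpha_j$ is a vertex class at $v_j$, $\beta_i$ is a second one at $v_{k_i+1}$, and $w_j$ is a long class. Since step $k_i+1$ is a pause, $\alpha_{k_i+1}+\beta_i=-u_{k_i}$. By telescoping and (c),
\begin{equation}\label{eq:relation}
\sum_{j=1}^{2n}\varepsilon_j\alpha_j=-\sum_{j\in J}\varepsilon_jt_j=-\sum_{j\in J}\varepsilon_jw_j+\sum_ic_iu_{k_i}.
\end{equation}
This is a linear relation among the members of $\cK$. The coefficient of $\alpha_{k_i+1}$ is $1+c_i$, that of $\beta_i$ is $c_i$, and all others are $\pm1$. So none of them is zero.

Let $K\subset L$ be the subgroup generated by $\cK$, or equivalently by the $\alpha_j$, $w_j$ and $u_{k_i}$.

\begin{claim}
There is an isomorphism $L/K\simeq H$ sending $u_j$ to the class of $h_j$ for $0\le j\le n$, and $t_1$ to $0$.
\end{claim}

\begin{proof}[Proof of Claim]
We have $L=2\bZ^E+K$, so $L/K=2\bZ^E/(K\cap2\bZ^E)$. As $\Theta_n$ is connected, a combination $\sum n_j\alpha_j$ lies in $2\bZ^E$ exactly when all $n_j$ have the same parity. Thus $K\cap2\bZ^E$ is generated by the $2\alpha_j$, $w_j$, $u_{k_i}$ and $\sum\varepsilon_j\alpha_j$. By \eqref{eq:relation} we may omit the last generator, and by twice \eqref{eq:relation} we may omit $2\alpha_{2n}$.

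Hence $L/K$ has generators $u_0,\dots,u_{2n-1},t_1,\dots,t_n$ and relations
\[
\varepsilon_j(u_j-u_{j-1})=t_j\ \ (1\le j<2n),\qquad t_j=-u_{k(j)}\ \ (j\in J),\qquad u_{k_i}=0 .
\]
The first family eliminates the $t_j$ and the $u_j$ with $j>n$. The second family, together with $u_0=0$, says that $u_0,\dots,u_n$ obey the recursion defining $h_0,\dots,h_n$. This leaves the free group $\bZ^r$ on $u_2,u_4,\dots,u_{2r}$, with $u_j=h_j$ and $t_1=-u_0=0$. The remaining relations are $\xi_i=0$.
\end{proof}

Let $\varphi\colon L\to H$ be the resulting surjection. Then (i) holds, and (iii) follows from (b) by using the long classes $t_1+u_k$. Finally, $\cK$ has $2n+(q+1)+(n-r)$ members, while $K$ has rank $3n-(r-q)$. The difference is $1$, which proves (ii).
\end{proof}

\subsection{Realization of a given manifold}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Put $H:=H_2(M)$ and write $b_3(M)=2+2d$ with $d\ge1$. By Lemma \ref{lem:generate}, there is a finite set $\Sigma=-\Sigma\subset H$, containing $0$, such that every element of $\fB(H)$ is a sum of classes $P(h)$ with $h\in\Sigma$. Take $\Theta_n$, $\varphi$ and $\cK$ as in Lemma \ref{lem:graph}. Let $X$ be a 3-fold attached to $\Theta_n$ as in Theorem \ref{thm:example}, so that $H_2(X)=L$ by Proposition \ref{prop:H2}.

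By Proposition \ref{prop:curves} and the paragraph before it, we can choose the following $(-1,-1)$-curves on $X$, all disjoint from one another.
\begin{enumerate}
\item[(1)] Curves $C_1,\dots,C_k$, namely one for each member of $\cK$ and $d-1$ further curves in one of the long classes of $\cK$.
\item[(2)] Finitely many curves in long classes with images in $\Sigma$, whose flops change $[X,\varphi]$ into $[M,\mathrm{id}]$. They exist by Lemma \ref{lem:flop} and Lemma \ref{lem:graph}(iii).
\item[(3)] One more curve $C_0$ in a long class with $\varphi[C_0]=0$.
\end{enumerate}
Flop the curves in (2). We get a rigid simply connected Calabi-Yau 3-fold $X'$ with $[X',\varphi]=[M,\mathrm{id}]$, on which $C_0,\dots,C_k$ are unchanged.

The relations among $[C_1],\dots,[C_k]$ form a space of dimension $d$. Dividing the coefficient of the repeated class equally among its $d$ curves, we obtain a relation with no zero coefficient. Proposition \ref{prop:smoothing} gives a simply connected Calabi-Yau 3-fold $X_s$ which satisfies the $\ddb$-lemma and has $b_3(X_s)=b_3(M)$. Moreover $\varphi$ induces an isomorphism $\bar\varphi\colon H_2(X_s)\to H$.

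The trace of the surgeries on $C_1,\dots,C_k$ is a spin bordism, and the map to $K(H,2)$ extends over it because $\varphi[C_i]=0$. Thus $[X_s,\bar\varphi]=[M,\mathrm{id}]$. By Theorem \ref{thm:class}(ii), $X_s$ is orientation-preservingly diffeomorphic to $M$.

Finally, the normal bundle of $C_0$ has $H^1=0$, so $C_0$ deforms to a curve on $X_s$ for small $s$. This curve is homologous to zero, and hence $X_s$ is not K\"ahler.
\end{proof}

\end{document}
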